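\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\OK}{\mathcal O}
\newcommand{\N}{\mathrm N}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Maj}{\operatorname{Maj}}
\newcommand{\step}[2]{\medskip\noindent\underline{\bf STEP #1}{\bf : #2}\par\smallskip}

\begin{document}

\title{Chowla's conjecture for Gauss sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g(c)$ be the normalized Gauss sum of order $n\ge 3$ and modulus $c$ in a number field containing the $n$th roots of unity. We prove the analogue of Chowla's conjecture for $g$: for any number of pairwise non-proportional linear forms $L_i$, the product $g(L_1(x))\cdots g(L_k(x))$ has mean value zero. The averages are unweighted, no scales are excluded, and no hypothesis is assumed. It follows that the Kummer classes of cubic Gauss sums at neighboring moduli are independent, that the phases of the coefficients of the cubic theta function have vanishing correlations of every order, and that Gauss sums satisfy Sarnak's conjecture. The proof shows that a nonzero correlation would force $g$ to correlate with a function having very few local patterns, and excludes this with Weil's bound.
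\end{abstract}

\maketitle

\section{Introduction}

Fix $n\ge3$ and a number field $K$ of degree $D$ which contains the $n$th roots of unity. Let $\OK$ be its ring of integers and $\mathfrak d$ its different. For nonzero $c\in\OK$ prime to $n\mathfrak d$ consider the normalized Gauss sum
$$g(c):=(\N c)^{-\frac12}\sum_{t\ (\mathrm{mod}\ c)}\Big(\frac tc\Big)_n e^{2\pi i\,\mathrm{Tr}(t/c)},$$
and put $g(c)=0$ for all other $c$. Each value of $g$ is zero or has absolute value $1$. For $e\in\mathbb Z$ we read $g(c)^e$ as $0$ when $g(c)=0$.

When $n=3$ and $K=\mathbb Q(\lambda)$, $\lambda=\sqrt{-3}$, these sums give the Fourier coefficients $\tau(\nu)$ of the cubic theta function. Goldfeld and Hinkle \cite{GH} used this to continue the cubic Pell equation $L$-function
$$L_d(s)=\sum_{\nu\in\lambda^{-3}\OK}\tau(\nu)\overline{\tau(1+d\nu)}\,|\nu(1+d\nu)|^{-s}$$
to $\mathrm{Re}(s)>\frac12$. This series measures how far the Gauss sums at two linearly related moduli depend on each other. Their method expands a product of two theta functions spectrally. It has no known analogue for three or more moduli, and for $n>3$ the theta coefficients are no longer given by the sums $g(c)$.

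Our main result treats every order $n$ and any number of moduli. We call linear forms $L_i(x)=a_ix+b_i$, with $a_i,b_i\in\OK$ and $a_i\neq0$, \emph{non-proportional} if $a_ib_j\ne a_jb_i$ for $i\ne j$. Throughout, $\Omega$ is a bounded Jordan measurable subset of $K\otimes\mathbb R$ of positive volume.

\begin{theorem}\label{Main}
Let $L_1,\dots,L_k$ be non-proportional linear forms, and let $e_1,\dots,e_k$ be integers such that $n\nmid 2e_i$ for at least one $i$. Let $f_1,\dots,f_k$ be multiplicative functions of ideals with $|f_i|\le1$. Then, as $X\to\infty$,
$$\sum_{x\in\OK\cap X\Omega}\ \prod_{i=1}^k g\big(L_i(x)\big)^{e_i}f_i\big(L_i(x)\big)=o\big(X^D\big),$$
uniformly in the $f_i$. In particular, for distinct $h_1,\dots,h_k\in\OK$,
$$\sum_{x\in\OK\cap X\Omega}g(x+h_1)\cdots g(x+h_k)=o\big(X^D\big).$$
\end{theorem}

\begin{remark}
Some condition on the exponents is needed. For cubic Gauss sums with $c\equiv1\pmod3$ one has
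\begin{equation}\label{Cube}
g(c)^3=\mu(c)\,c/|c|
\end{equation}
(see \cite[\S2]{DR}), so $g(x)^6g(x+3)^{-6}$ does not oscillate. Our method says nothing when every $e_i$ is divisible by $3$, a case which contains Chowla's conjecture for the M\"obius function of $K$. It also gives no power saving.
\end{remark}

Formula \eqref{Cube} determines $g(c)$ up to a cube root of unity, and Kummer asked which root occurs. For squarefree $c\equiv1\pmod3$, the \emph{Kummer class} of $c$ is the one of the intervals $[-2,-1)$, $[-1,1]$, $(1,2]$ that contains $2\,\mathrm{Re}\,g(c)$.

\begin{theorem}\label{Kummer}
Let $n=3$ and $K=\mathbb Q(\lambda)$. Let $L_1,\dots,L_k$ be non-proportional linear forms whose values are $\equiv1\pmod 3$, and let $N(X)$ be the number of $x\in\OK$ with $|x|\le X$ for which all $L_i(x)$ are squarefree. Then each of the $3^k$ sequences of Kummer classes is taken by $(L_1(x),\dots,L_k(x))$ for $3^{-k}N(X)+o(X^2)$ of these $x$.
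\end{theorem}

The next theorem concerns the analogues of the coefficients of $L_d(s)$ with more factors.

\begin{theorem}\label{Theta}
Let $K=\mathbb Q(\lambda)$, let $L_1,\dots,L_k$ be non-proportional linear forms, and let each $\tau_i$ be $\tau$ or $\overline\tau$. If $k\le3$, then
$$\sum_{\nu\in\lambda^{-3}\OK,\ |\nu|\le X}\tau_1\big(L_1(\nu)\big)\cdots\tau_k\big(L_k(\nu)\big)=o(X^2).$$
The same holds for every $k$ if $\tau$ is replaced by its phase $\tau/|\tau|$ (read as $0$ where $\tau=0$), or by $\tau\cdot\one_{|\tau|\le T}$ with $T$ fixed.
\end{theorem}

The restriction $k\le3$ arises only because $\tau$ is large at integers with a large cube factor. For large $k$, removing it would require bounds for solutions of simultaneous cubic Pell equations. We also obtain the analogue of Sarnak's conjecture \cite{Sa}.

\begin{theorem}\label{Sarnak}
Let $(T^x)_{x\in\OK}$ be a continuous action of the additive group $\OK$ on a compact metric space $Y$, with topological entropy zero. Then for every $n\geq3$, $f\in C(Y)$ and $y\in Y$,
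$$\sum_{x\in\OK\cap X\Omega}g(x)f(T^xy)=o\big(X^D\big).$$
\end{theorem}

Much is known about one Gauss sum at a time. Equidistribution over primes is due to Heath-Brown and Patterson \cite{HBP} for $n=3$ and to Patterson \cite{Pa2} in general. The cubic bias was established by Dunn and Radziwi\l\l\ \cite{DR} under GRH, and an unconditional proof is given in the preprint \cite{O2}. Apart from the cubic two-point case of \cite{GH}, we know of no earlier result on correlations at shifted moduli. Conjectures of Chowla and Sarnak type for Kloosterman sums are studied in \cite{ESS}.

For ordinary multiplicative functions, Tao \cite{Ta} proved the two-point Chowla conjecture with logarithmic weights, and the bound was improved in \cite{HR,Pi}. Tao and Ter\"av\"ainen \cite{TT} obtained the cases of odd order, and of order two, outside a set of scales of logarithmic density zero. The preprint \cite{O1} proves the two-point case at every scale. The arguments in these papers that reach every scale treat two factors, and those that treat more factors use the entropy decrement method, which discards some scales. We use none of these results.

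The only property of $g$ that we need is the relation $g(\pi x)=g(\pi)\big(\frac x\pi\big)_n^2\,g(x)$ for suitable primes $\pi$. Theorem \ref{General} applies to any function with such a relation, and its proof has two halves.

The first half (Proposition \ref{Structure}) shows that a nonzero correlation forces $g$ to correlate with a function which has at most $\exp(H^{1/10})$ patterns on blocks of $H$ points. We multiply the points $x+h_i$ by a product $a$ of many primes. The point $a(x+h_i)$ then lies on many of the dilated configurations, because prime factors of $a$ can be traded for prime factors of $x+h_i$. So the value at a point can be predicted from the values at its neighbors, these from their neighbors, and so on. In \S\ref{TreeSection} we show that the loss in this process does not grow with the number of rounds. In \S\ref{StructureSection} we show that the incoming primes can be confined to short lists fixed in advance. After enough rounds nearly all prime factors of $a$ come from these lists, and the prediction uses very few values.

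The second half (Proposition \ref{Orthogonal}) shows that $g$ cannot correlate with such a function. The characters $\big(\frac{\cdot}{\pi}\big)_n^2$ supply independent signs, and there are too few patterns to match them.

Several ingredients are borrowed. Dilation by primes is the starting point of \cite{Ta}, and products of primes are used in \cite{Pi,O1}. Lemma \ref{TreeLemma} iterates a regularity lemma of the kind in \cite{TTV}, with random formulas in the spirit of \cite{Va}. Predicting from a small sample is familiar from dense optimization problems \cite{AKK}. The second half begins with the argument of K\'atai \cite{Ka} and Bourgain--Sarnak--Ziegler \cite{BSZ}. Orthogonality of the Liouville function to sequences with few patterns is studied in \cite{Mc}.

\section{Basic notation}

In \S2 and \S\S\ref{SimpleSection}--\ref{OrthogonalSection}, $K$ may be any number field of degree $D$.

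\medskip
$\bullet$ $K_\infty:=K\otimes\mathbb R$, $\|x\|$ is the largest absolute value of a conjugate of $x$, and $\N x$ is the absolute value of the norm.

$\bullet$ $\mathcal F\subset K_\infty$ is the cube $[-\frac12,\frac12)^D$ in a fixed integral basis.

$\bullet$ $W:K_\infty\to[0,1]$ is a Lipschitz function of compact support.

$\bullet$ $\EE f$ denotes an expectation, or the mean of a periodic function $f$ on $\OK$.

\begin{definition}{\bf (Tiles)}
For nonzero $A\in\OK$, the \emph{$A$-tiles} are the sets $Ay+(A\mathcal F\cap\OK)$ with $y\in\OK$. They partition $\OK$, and each has $\N A$ points.
\end{definition}

\begin{definition}{\bf (Admissible sets of primes)}
A set $\mathcal P\subset\OK$ of generators of distinct prime ideals is \emph{admissible} if $\|\pi\|\ll(\N\pi)^{1/D}$ for $\pi\in\mathcal P$ and, for all large $Q$,
$$\sum_{\pi\in\mathcal P,\ Q<\N\pi\le Q^2}\frac1{\N\pi}\gg1.$$
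\end{definition}

All conjugates of $\pi\in\mathcal P$ then have size $\asymp(\N\pi)^{1/D}$. We often use Chebyshev's bound: $O(Y/\log Y)$ prime ideals have norm at most $Y$.

For each nonzero ideal $\mathfrak m$ there is an admissible set $\mathcal P_{\mathfrak m}$ of primes $\pi\equiv1\pmod{\mathfrak m}$. Indeed, the prime ideals with such a generator have positive density, by the prime ideal theorem for ray classes. The units $\equiv1\pmod{\mathfrak m}$ have finite index in $\OK^\times$, so the generator can be chosen with $\|\pi\|\ll(\N\pi)^{1/D}$.

\begin{definition}{\bf (Twisted multiplicative functions)}
Let $\mathcal P$ be admissible. A function $F:\OK\to\mathbb C$ with $|F|\le1$ is \emph{twisted multiplicative} if for each $\pi\in\mathcal P$ there are a number $\gamma_\pi$ with $|\gamma_\pi|=1$ and a character $\chi_\pi$ of $(\OK/\pi)^\times$ such that
$$F(\pi x)=\gamma_\pi\,\chi_\pi(x)\,F(x)\qquad(\pi\nmid x).$$
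It is \emph{genuine} if every $\chi_\pi$ is nontrivial. We extend $\chi_\pi$ by zero.
\end{definition}

\section{Gauss sums}

\begin{lemma}{\bf (Twisted multiplicativity of $g$)}\label{GaussTwist}
Let $\mathfrak m$ be divisible by a sufficiently high power of $n\mathfrak d$. For $\pi\in\mathcal P_{\mathfrak m}$ and $\pi\nmid x$ we have
$g(\pi x)=g(\pi)\big(\frac x\pi\big)_n^2\,g(x)$ and $|g(\pi)|=1$. Hence $g^e$ is twisted multiplicative, and it is genuine if $n\nmid2e$.
\end{lemma}

\begin{proof}
We may assume that $x$ is prime to $n\mathfrak d$. The Chinese remainder theorem gives
$g(\pi x)=\big(\frac x\pi\big)_n\big(\frac\pi x\big)_n g(\pi)g(x)$.
The field $K$ has no real place, and $\pi$ is an $n$th power at every place dividing $n$. So the two symbols are equal by the reciprocity law. Finally, $\big(\frac\cdot\pi\big)_n$ has order exactly $n$, and $t\mapsto e^{2\pi i\mathrm{Tr}(t/\pi)}$ is nontrivial because $\pi\nmid\mathfrak d$.
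\end{proof}

The following moment bound goes back to Davenport and Erd\H os \cite{DE}.

\begin{lemma}{\bf (Moments of character sums)}\label{Weil}
Let $\chi$ be a nontrivial multiplicative character of $\mathbb F_q$ and let $u$ be uniform in $\mathbb F_q$. For complex numbers $c_j$ $(j\in\mathbb F_q)$ and an integer $t\ge1$,
$$\EE\Big|\sum_jc_j\chi(u+j)\Big|^{2t}\le\Big(t^2\sum_j|c_j|^2\Big)^t+\frac{2t}{\sqrt q}\Big(\sum_j|c_j|\Big)^{2t}.$$
\end{lemma}

\begin{proof}
Expand as a sum over $(j_1,\dots,j_{2t})$. If some value occurs exactly once, the mean over $u$ has absolute value at most $2t/\sqrt q$, by Weil's bound \cite[Theorem 5.41]{LN}. Every other tuple defines a partition of the $2t$ indices into blocks of size at least $2$. There are at most $t^{2t}$ such partitions, and each contributes at most $(\sum|c_j|^2)^t$.
\end{proof}

\section{The cubic theta function}

Here $n=3$ and $K=\mathbb Q(\lambda)$, and we put $\tau(0)=0$. Patterson's formula (\cite[Theorem 8.1]{Pa1}, recalled in \cite[\S3]{GH}) has the following shape. The coefficient $\tau(\nu)$ vanishes unless $\nu=\varepsilon\lambda^jab^3$, where $\varepsilon$ is a unit, $j\ge-3$, $a\equiv b\equiv1\pmod3$ and $a$ is squarefree. In that case
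$$\tau(\nu)=c_{\varepsilon,j}\Big(\frac{u_{\varepsilon,j}}a\Big)_3\overline{g(a)}\,|b|,$$
where $c_{\varepsilon,j}\ll3^{j/6}$ (it may be zero) and $u_{\varepsilon,j}$ is a unit times a power of $\lambda$.

\begin{lemma}{\bf (Two properties of $\tau$)}\label{ThetaTwist}
Put $\tau^*(x)=\tau(\lambda^{-3}x)$ for $x\in\OK$. If $\pi\equiv1\pmod9$ is prime and $\pi\nmid x$, then
$\tau^*(\pi x)=\overline{g(\pi)}\big(\frac x\pi\big)_3\tau^*(x)$. Moreover
$\sum_{|x|\le X}|\tau^*(x)|^{7/2}\ll X^2$.
\end{lemma}

\begin{proof}
Multiplication by $\pi$ replaces $a$ by $\pi a$. Units and $\lambda$ are cubes modulo $\pi$, and $g(\pi a)=g(\pi)\big(\frac a\pi\big)_3^2g(a)$ by cubic reciprocity. This proves the first claim. If $y^3$ is the largest cube dividing $x$, then $\tau^*(x)\ll|y|$. So the sum in the second claim is $\ll\sum_{y\ne0}|y|^{7/2}X^2|y|^{-6}\ll X^2$.
\end{proof}

\section{Correlations and simple functions}\label{SimpleSection}

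Fix an admissible set $\mathcal P$ and distinct $h_1,\dots,h_k\in\OK$. All results of the introduction will follow from the next theorem.

\begin{theorem}{\bf (Correlations of twisted multiplicative functions)}\label{General}
If $F_1,\dots,F_k$ are twisted multiplicative and $F_1$ is genuine, then
$$\sum_{x\in\OK\cap X\Omega}F_1(x+h_1)\cdots F_k(x+h_k)=o\big(X^D\big),$$
uniformly in $F_1,\dots,F_k$.
\end{theorem}

\begin{definition}{\bf (Simple functions)}
Let $A\in\OK$ be nonzero and $H=\N A$. A function $\xi:\OK\to\mathbb R$ is \emph{$A$-simple} if the following hold.
\begin{enumerate}
\item As $y$ runs over $\OK$, at most $\exp(H^{1/10})$ different functions $z\mapsto\xi(Ay+z)$ occur on $A\mathcal F\cap\OK$. We call them the \emph{patterns} of $\xi$.
\item We have $|\xi|\le w$, where $w$ is periodic modulo an ideal of norm at most $\exp(H^{1/10})$, $\EE w\le1$ and $\EE w^2\le H^{1/200}$.
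\end{enumerate}
\end{definition}

\begin{proposition}{\bf (A correlation produces a simple function)}\label{Structure}
Let $k\ge2$ and fix $W$ and $\delta>0$. There is $\eta>0$ with the following property. For every $H_0$ there is a finite set $\mathcal A\subset\OK$ of elements of norm at least $H_0$ such that, if $X$ is large and $F_1,\dots,F_k$ are twisted multiplicative with
\begin{equation}\label{Hyp}
\Big|\sum_{x\in\OK}W\Big(\frac xX\Big)\prod_{i=1}^kF_i(x+h_i)\Big|\ge\delta X^D,
\end{equation}
then for some $A\in\mathcal A$ and some $A$-simple $\xi$,
$$\Big|\sum_{v\in\OK}W\Big(\frac v{AX}\Big)F_1(v)\xi(v)\Big|\ge\eta\,\N A\cdot X^D.$$
The threshold for $X$ does not depend on the $F_i$.
\end{proposition}

\begin{proposition}{\bf (Orthogonality to simple functions)}\label{Orthogonal}
Let $H=\N A$ be large, and let $X$ be large in terms of $A$. For every genuine $F$ and every $A$-simple $\xi$,
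$$\sum_{v\in\OK}W\Big(\frac v{AX}\Big)F(v)\xi(v)\ll\frac{HX^D}{\sqrt{\log H}}.$$
The implied constant depends only on $K$, $\mathcal P$ and $W$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{General}]
By adding a constant factor $F_2=1$ we may assume $k\ge2$. If $H_0$ is large in terms of $\eta$, the two propositions show that \eqref{Hyp} fails for all large $X$. Now approximate $\one_\Omega$ by Lipschitz functions $W$.
\end{proof}

\section{Majority trees}\label{TreeSection}

This section contains no arithmetic. Let $k\ge2$, let $V$ be a finite set, and let $\mu$ be a measure on $V$ with positive weights and total mass at most $1$. Write $\langle f,f'\rangle=\int ff'\,d\mu$ and $\mathcal B=[-1,1]^V$.

For $1\le i\le k$ let $\mathcal C_i$ be a finite probability space, whose elements we call \emph{colors}. For each $c\in\mathcal C_i$ let $\mathcal D_{i,c}$ be a multilinear map from tuples $(f_j)_{j\ne i}$ of real functions on $V$ to real functions on $V$, which sends $\mathcal B^{k-1}$ into $\mathcal B$. Put $\mathcal D_i=\EE_c\mathcal D_{i,c}$. We assume that
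$$\Lambda(f_1,\dots,f_k):=\big\langle f_i,\ \mathcal D_i\big((f_j)_{j\ne i}\big)\big\rangle$$
does not depend on $i$.

Let $r$ be odd. Let $\Maj:[-1,1]^r\to[-1,1]$ be the function which is affine in each variable and equals the majority on $\{\pm1\}^r$.

\begin{definition}{\bf (Trees)}
A \emph{tree} $\mathsf T$ of depth $0$, of any type, is a function $V\to\{\pm1\}$. This function is also its \emph{value} $[\mathsf T]$. A tree of depth $t+1$ and type $i$ consists of a color $c\in\mathcal C_i$ and, for each $j\ne i$, trees $\mathsf T_{j,1},\dots,\mathsf T_{j,r}$ of depth $t$ and type $j$. Its value is
$$[\mathsf T]:=\mathcal D_{i,c}\Big(\big(\Maj([\mathsf T_{j,1}],\dots,[\mathsf T_{j,r}])\big)_{j\ne i}\Big)\in\mathcal B.$$
\end{definition}

Thus a tree of given depth and type has a fixed shape, with a color at each internal node and a sign function at each leaf. We call a random tree \emph{fair} if its colors are independent and each has the law of the corresponding $\mathcal C_i$. The leaves may have any distribution.

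\begin{lemma}{\bf (Prediction at any depth)}\label{TreeLemma}
Let $f_1,\dots,f_k\in\mathcal B$ and $s\ge1$. There is a fair random tree $\mathsf T$ of depth $s$ and type $1$ such that
$$\EE\big\langle f_1,[\mathsf T]\big\rangle\ge\Lambda(f_1,\dots,f_k)-\frac{3(k+1)}{\sqrt r}.$$
\end{lemma}

\begin{proof}
Put $\psi(z)=\Maj(z,\dots,z)$. This is the expected majority of $r$ independent signs of mean $z$, and it is an odd increasing bijection of $[-1,1]$. The function $\Theta(y)=\int_0^y\psi^{-1}$ is even and convex. By Hoeffding's inequality,
$$0\le\Theta\le\Theta(1)=\int_0^1(1-\psi(z))\,dz\le\int_0^\infty2e^{-rz^2/2}\,dz\le\frac3{\sqrt r}.$$

Define $\mathcal T_{0,i}=\mathcal B$, and let $\mathcal T_{t+1,i}$ be the convex hull of the functions
$$\mathcal D_i\big((\psi\circ z_j)_{j\ne i}\big),\qquad z_j\in\mathcal T_{t,j}.$$
By induction these sets are compact, convex and symmetric, and $\mathcal T_{t+1,i}\subset\mathcal T_{t,i}$.

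Every element of $\mathcal T_{t,i}$ is the expected value of a fair random tree of depth $t$ and type $i$. For $t=0$, round to random signs. For the inductive step, choose one term of the convex combination at random. Then choose independently a color, and $r$ fair trees with expected value $z_j$ for each $j\neq i$. The expected value is correct by multilinearity. The law of the colors does not depend on the term chosen, so the tree is fair.

We now construct $f_i^t\in\psi\circ\mathcal T_{t,i}$, starting from $f_i^0=f_i$. Let $z\in\mathcal T_{t+1,i}$ minimize
$$\int\Big(\int_0^{z(v)}\psi-f_i^t(v)z(v)\Big)\,d\mu(v),$$
and put $f_i^{t+1}=\psi\circ z$. Minimality gives $\langle f_i^t-f_i^{t+1},z'-z\rangle\le0$ for all $z'\in\mathcal T_{t+1,i}$. Since $z=\Theta'(f_i^{t+1})$, the convexity of $\Theta$ and the symmetry of $\mathcal T_{t+1,i}$ give
\begin{equation}\label{Telescope}
\big|\langle f_i^t-f_i^{t+1},z'\rangle\big|\le\langle f_i^t-f_i^{t+1},z\rangle\le\int\big(\Theta(f_i^t)-\Theta(f_i^{t+1})\big)\,d\mu
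\end{equation}
for all $z'\in\mathcal T_{t+1,i}$. The right side sums over $t$ to at most $3/\sqrt r$.

Both $f_j^t$ and $f_j^{t+1}$ lie in $\psi\circ\mathcal T_{t,j}$. So if we pass from $\Lambda(f^t)$ to $\Lambda(f^{t+1})$ one argument at a time, each change is bounded by \eqref{Telescope}. Hence $\Lambda(f^{s-1})\ge\Lambda(f^0)-3k/\sqrt r$.

Finally put $z'=\mathcal D_1((f_j^{s-1})_{j\ne1})$. It lies in $\mathcal T_{s,1}$, and so in $\mathcal T_{t+1,1}$ for all $t<s$. By \eqref{Telescope},
$$\langle f_1,z'\rangle\ge\langle f_1^{s-1},z'\rangle-3/\sqrt r=\Lambda(f^{s-1})-3/\sqrt r.$$
Representing $z'$ by a fair tree completes the proof.
\end{proof}

\section{From a correlation to a simple function}\label{StructureSection}

This section proves Proposition \ref{Structure} in six steps. Write $\Phi(x)=\prod_iF_i(x+h_i)$.

We choose a large integer $\ell$ first, then a large number $Q$, and then let $X$ be large. Implied constants may depend on $K,\mathcal P,k,h_i,W,\delta$. They depend on $\ell$ only when this is indicated, and $o(1)$ refers to $Q\to\infty$ with $\ell$ fixed. Put
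$$\ell'=4000Dk\ell,\qquad s=\big\lfloor Q^{1/(1000D)}\big\rfloor,\qquad s'=\lfloor s/100\rfloor,\qquad E=\big\lceil Q^{1/100}\big\rceil.$$

Let $\mathcal Q=\{\pi\in\mathcal P:Q<\N\pi\le Q^2\}$ and $\vartheta=\sum_{\pi\in\mathcal Q}1/\N\pi\asymp1$. A \emph{random prime} is an element of $\mathcal Q$ chosen with probability $\PP(\pi)=1/(\vartheta\N\pi)$. A \emph{random list} has independent random primes as entries, and random permutations are uniform. Lists will come in pairs such as $\mathbf a,\mathbf a'$, and the italic letter $a$ then denotes the product of all entries of both lists.

Let $\omega(x)$ be the number of primes of $\mathcal Q$ dividing $x$. By the Chinese remainder theorem,
\begin{equation}\label{Omega}
\EE\,\omega^t\le t!\,\EE e^{\omega}\ll t!\qquad(t\ge1).
\end{equation}

\step{1}{Marking prime factors of the $x+h_i$.}

For each $i$ let $\mathbf p_i,\mathbf p_i'$ be random lists of lengths $\ell,\ell'$. We call their entries \emph{marks}. Define
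$$\Delta_Q(x)=\EE\Big[\one_{\text{all marks distinct}}\prod_{i=1}^k\N p_i\cdot\one_{p_i\mid x+h_i}\Big].$$
This periodic function has mean $1-o(1)$. It is at most $\prod_i(\omega(x+h_i)/\vartheta)^{\ell+\ell'}$, so its mean square is $O_\ell(1)$ by \eqref{Omega}.

The functions $\Delta_Q$ with $Q=Q_0^{2^j}$, $1\le j\le J$, have coprime periods. Their average therefore differs from $1$ by $O_\ell(J^{-1/2})+o(1)$ in the $L^1$ mean. Take $J$ large in terms of $\ell$, and $Q_0\ge H_0$ large. By \eqref{Hyp}, one of these $J$ values of $Q$ satisfies
\begin{equation}\label{Marked}
\Big|\sum_x\Delta_Q(x)W(x/X)\Phi(x)\Big|\ge\tfrac12\delta X^D.
\end{equation}
We fix this $Q$.

\step{2}{Dilating by a product of many primes.}

Let $U=\{u\in K_\infty:\|u-1\|\le\epsilon\}$, where $\epsilon$ is a small constant, independent of $\ell$, chosen below. Let $\Pi_t$ be the set of products of $t$ primes of $\mathcal Q$. In logarithmic coordinates on $K_\infty^\times$, the set $U\Pi_t$ lies in a tube of length $O(t\log Q)$ and width $O(t)$. Hence
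\begin{equation}\label{Cover}
U\Pi_t\ \text{ is covered by $O(t^D\log Q)$ sets }uU.
\end{equation}
For a single random prime, Chebyshev's bound gives
\begin{equation}\label{Spread}
\PP(\pi\in uU)\ll1/\log Q\qquad(u\in K_\infty^\times).
\end{equation}

Let $\mathbf a,\mathbf a'$ be random lists of lengths $s-\ell$ and $s'-\ell'$. Choose $I=uU$ so that $Z:=\PP(a\in I)$ is as large as possible. By \eqref{Cover}, $Z\gg1/(s^D\log Q)$. Let $A$ be one of the values of $a$ in $I$. Then
$$\|a/A-1\|\le4\epsilon\quad(a\in I),\qquad H:=\N A\ge Q^s.$$
The element $A$ is chosen depending only on $Q$, and $\mathcal A$ is the set of the $J$ elements so obtained.

Let $\mathfrak r=\prod_{\pi\in\mathcal Q}\pi^2$. Let $R\asymp X$ be a positive rational integer divisible by $\mathfrak r$, such that $R\mathcal F$ contains $2X\operatorname{supp}W$ and the ball $\|x\|\le X$ with room to spare. Put $G=\OK/AR\OK$, so that $|G|=HR^D$. Using representatives in $AR\mathcal F$, define functions on $G$ by
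$$f_1(v)=W(v/AX)F_1(v),\qquad f_i(v)=F_i(v)\quad(i\ge2).$$

An \emph{edge} $e$ consists of
\begin{itemize}
\item lists $\mathbf a,\mathbf a'$ and $\mathbf p_i,\mathbf p_i'$ $(1\le i\le k)$ of the lengths above, with all entries distinct and with $a\in I$;
\item permutations $\alpha_i\in S_s$ and $\alpha_i'\in S_{s'}$ $(1\le i\le k)$;
\item an element $y\in G$ such that $ap_i\mid y+ah_i$ for every $i$.
\end{itemize}
Its weight is
$$\wt(e)=\frac1Z\,\PP(\text{these lists and permutations})\,\frac{\N(ap_1\cdots p_k)}{|G|}.$$
The conditions on $y$ define one class modulo $ap_1\cdots p_k$, so the total weight is at most $1$.

Write $y=ax$. If $a$ is prime to every $x+h_i$, then repeated use of twisted multiplicativity gives
$$\sigma(e)\prod_iF_i(y+ah_i)=\Phi(x),$$
where $|\sigma(e)|=1$ and $\sigma(e)$ depends only on the lists and on $y$ modulo $a^2$. Otherwise put $\sigma(e)=0$. We claim that
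$$\sum_e\wt(e)\sigma(e)\prod_if_i(y+ah_i)=R^{-D}\sum_x\Delta_Q(x)W(x/X)\Phi(x)+O(\epsilon)+o(1),$$
with an implied constant independent of $\epsilon$. Indeed, $\N a=H(1+O(\epsilon))$, and
$$W\big(a(x+h_1)/AX\big)=W(x/X)+O(\epsilon),$$
both sides being supported on $\|x\|\ll X$. The edges with $\sigma(e)=0$ have total weight $O(s/Q)$. Given $a\in I$, the probability that an entry of $\mathbf a$ or $\mathbf a'$ equals another entry or a mark is $O(s^2/QZ)=o(1)$. This proves the claim.

Now fix $\epsilon$ small. Replace $\sigma$ and each $f_i$ by its real or imaginary part, and change the sign of $\sigma$ if necessary. By \eqref{Marked}, some such choice gives
\begin{equation}\label{EdgeSum}
\sum_e\wt(e)\sigma(e)\prod_if_i(y+ah_i)\ge\delta_1,
\end{equation}
where $\delta_1>0$ does not depend on $\ell$ or $Q$.

\step{3}{The edges through a vertex are well distributed.}

A \emph{vertex} is a triple $\mathbf v=(v,\mathbf b,\mathbf b')$. Here $\mathbf b$ (the \emph{long list}) and $\mathbf b'$ (the \emph{short list}) have lengths $s$ and $s'$, all their entries are distinct, $b\in I\Pi_{\ell+\ell'}$, and $v\in G$ is divisible by $b$. Let $V$ be the set of vertices.

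For random lists we have $\PP(b\in uU)\le Z$ for all $u$, by the maximality of $Z$. So \eqref{Cover} gives
$$\PP(b\in I\Pi_{\ell+\ell'})\le Z_+:=C_1\ell^DZ\log Q$$
for a suitable constant $C_1$. Thus
$$\mu(v,\mathbf b,\mathbf b')=\frac1{Z_+}\,\PP(\mathbf b,\mathbf b')\,\frac{\N b}{|G|}$$
is a measure on $V$ of mass at most $1$. The $i$th vertex of an edge is
$$\mathbf v_i(e)=\big(y+ah_i,\ \alpha_i(\mathbf a,\mathbf p_i),\ \alpha_i'(\mathbf a',\mathbf p_i')\big),$$
where the permutations act on the concatenated lists. A vertex therefore does not record which of its primes are marks.

Write $\alpha=(\alpha_1,\dots,\alpha_k)$, and call $\mathbf s_i(e)=(\mathbf p_j)_{j\ne i}$ the $i$th \emph{seed} of $e$. Let $\rho_i(\mathbf v,\alpha,\mathbf s)$ be the density of the image of $\wt$ under $e\mapsto(\mathbf v_i(e),\alpha,\mathbf s_i(e))$, with respect to $\mu\times\PP\times\PP$.

\begin{lemma}{\bf (Second moments)}\label{Second}
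We have
$$\int\EE_\alpha\big(\EE_{\mathbf s}\rho_i\big)^2d\mu\ll\ell^D,\qquad\int\EE_{\alpha,\mathbf s}\,\rho_i^2\,d\mu\ll_\ell1.$$
\end{lemma}

\begin{proof}
The vertex $\mathbf v_i(e)$ and the permutations $\alpha_i,\alpha_i'$ determine $\mathbf a,\mathbf a',\mathbf p_i,\mathbf p_i'$ and $y$. Hence
$$\rho_i=\frac{Z_+}Z\,\EE_{\alpha_i',\,(\mathbf p_j')_{j\ne i}}\Big[\one_{a\in I}\,\one_{\text{distinct}}\prod_{j\ne i}\N p_j\cdot\one_{p_j\mid v+a(h_j-h_i)}\Big].$$
After expanding the square, each of the two integrals is at most
\begin{equation}\label{Expanded}
\frac{Z_+}{Z^2}\,\EE\big[\one_{a\in I}\,\one_{\tilde a\in I}\,\Gamma\big].
\end{equation}
The expectation is over $\mathbf b,\mathbf b'$ and $\alpha_i$, over two independent choices of $\alpha_i'$ (giving $a$ and $\tilde a$), and over two families of marks with indices $j\neq i$. The two families are independent in the first integral, and they share the seed in the second. The factor $\Gamma$ is the mean, over multiples $v$ of $b$, of the product of the two expressions $\one_{\rm distinct}\prod_{j\neq i}(\cdots)$.

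Assume the distinctness conditions hold, so that all these marks are prime to $b$. Let $\pi$ be a prime common to the two families, with index $j$ in the first and $j'$ in the second. Its two congruences on $v$ are compatible only if
\begin{equation}\label{Compatible}
\pi\mid a(h_j-h_i)-\tilde a(h_{j'}-h_i).
\end{equation}
So $\Gamma=0$ unless every common prime satisfies \eqref{Compatible}, and then $\Gamma$ is the product of their norms.

Suppose first that the two permutations select different subsets of $\mathbf b'$ as marks. Cancel the common factors of $a$ and $\tilde a$ in \eqref{Compatible}. What remains is nonzero for large $Q$, since a prime dividing $a$ but not $\tilde a$ cannot divide $h_{j'}-h_i$. Its norm is $Q^{O_\ell(1)}$. Thus all common primes lie in a set $\mathcal Z\subset\mathcal Q$ of size $O_\ell(1)$ which does not depend on the two families.

Now average over the families, summing over the $O_\ell(1)$ ways in which their entries can coincide. A coincidence between two independent marks contributes a factor
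$$\sum_{\pi\in\mathcal Z}\PP(\pi)^2\,\N\pi\ll_\ell Q^{-1}.$$
An entry of a shared seed contributes $\sum_{\pi\in\mathcal Z}\PP(\pi)\N\pi\ll_\ell1$. So the average of $\Gamma$ is at most $1+o(1)$ in the first integral and $O_\ell(1)$ in the second. Moreover, $\tilde a$ involves an entry of $\mathbf b'$ which $a$ does not involve. Averaging over this entry first, \eqref{Spread} gives
$$\PP(a\in I,\ \tilde a\in I)\ll Z/\log Q.$$
As $Z_+/(Z\log Q)=C_1\ell^D$, this case contributes $O(\ell^D)$ and $O_\ell(1)$, respectively, to \eqref{Expanded}.

The two permutations select the same subset with probability $\binom{s'}{\ell'}^{-1}\ll_\ell Q^{-4k\ell}$. In that case we take $\mathcal Z=\mathcal Q$. The two factors above are then $O(1)$ and $O(Q^2)$, so the average of $\Gamma$ is $O_\ell(Q^{2k\ell})$. The contribution to \eqref{Expanded} is $O_\ell(Q^{-2k\ell}\log Q)=o(1)$.
\end{proof}

\step{4}{Applying the tree lemma.}

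Let a color of type $i$ be a tuple $c=(\alpha;\mathbf s^1,\dots,\mathbf s^E)$, consisting of random permutations $\alpha$ and $E$ independent random seeds. We refine each edge, and split its weight accordingly, by choosing for each $i$ a uniform index in $\{1,\dots,E\}$ and $E-1$ further random seeds. Placing $\mathbf s_i(e)$ at the chosen index gives a color $c_i(e)$.

The image of $\wt$ under $e\mapsto(\mathbf v_i(e),c_i(e))$ has density
$$\rho_i^*(\mathbf v,c)=\frac1E\sum_{t=1}^E\rho_i(\mathbf v,\alpha,\mathbf s^t)$$
with respect to $\mu\times\PP$. The seeds are independent, so for large $Q$ Lemma \ref{Second} gives
$$\sum_e\wt(e)\,\rho_i^*\big(\mathbf v_i(e),c_i(e)\big)=\int\EE_c(\rho_i^*)^2\,d\mu\ll\ell^D+O_\ell(1/E)\ll\ell^D.$$
Hence there is $C\asymp\ell^D$, independent of $Q$, such that the edges with $\rho_i^*(\mathbf v_i(e),c_i(e))>C$ for some $i$ have total weight at most $\delta_1/2$. We redefine $\sigma(e)=0$ on these edges and put
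$$\mathcal D_{i,c}\big((\phi_j)_{j\ne i}\big)(\mathbf v)=\frac1{C\mu(\mathbf v)\PP(c)}\sum_{\substack{\mathbf v_i(e)=\mathbf v\\ c_i(e)=c}}\wt(e)\,\sigma(e)\prod_{j\ne i}\phi_j\big(\mathbf v_j(e)\big).$$
These maps satisfy the hypotheses of \S\ref{TreeSection}, with
$$\Lambda(\phi_1,\dots,\phi_k)=\frac1C\sum_e\wt(e)\sigma(e)\prod_i\phi_i(\mathbf v_i(e)).$$

Regard the $f_i$ as functions on $V$ through the coordinate $v$. By \eqref{EdgeSum} we have $\Lambda(f_1,\dots,f_k)\ge\delta_1/2C$. Choose an odd $r\ll\ell^{2D}$ with $3(k+1)/\sqrt r\le\delta_1/4C$. Lemma \ref{TreeLemma} gives a fair random tree of depth $s$ and type $1$ such that
\begin{equation}\label{TreeCorr}
\EE\big\langle f_1,[\mathsf T]\big\rangle\ge\delta_1/4C.
\end{equation}
Since $r$ grows only polynomially in $\ell$, we can now fix $\ell$ so large that
\begin{equation}\label{Ell}
4kr\le e^{\ell/100}.
\end{equation}

\step{5}{The tree replaces nearly all of the long list.}

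To evaluate $[\mathsf T]$ at a vertex, one follows paths from the root to the leaves. In passing from a node of type $i$ and color $c$ to a child of type $j$, one moves from $\mathbf v_i(e)$ to $\mathbf v_j(e)$ along an edge with $c_i(e)=c$. This adds $a(h_j-h_i)$ to the coordinate $v$. It changes the long list in three stages: apply $\alpha_i^{-1}$, replace the last $\ell$ entries by $\mathbf p_j$, and apply $\alpha_j$. The permutations are given by $c$, and $c$ leaves at most $E$ possibilities for $\mathbf p_j$.

Thus the colors on a path determine which entries of the initial long list survive to the leaf, and in which positions. Because the tree is fair, each step deletes a uniformly random set of $\ell$ positions, independent of the earlier colors. So a given set of at least $s/100$ initial entries survives all $s$ steps with probability at most $(1-\frac1{100})^{\ell s}$.

There are at most $2^s$ such sets and at most $(kr)^s$ paths. By \eqref{Ell}, outside an event of probability at most $2^{-s}$, fewer than $s/100$ entries survive on every path. In view of \eqref{TreeCorr}, we may fix one tree $\mathsf T$ which has this property and satisfies
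\begin{equation}\label{Fixed}
\big\langle f_1,[\mathsf T]\big\rangle\ge\delta_1/8C.
\end{equation}

For this tree, the pairs $(\mathbf b,\mathbf b')$ that can be reached at a given leaf, from all starting vertices together, number at most
\begin{equation}\label{Reach}
|\mathcal Q|^{s/100}\cdot E^s\cdot|\mathcal Q|^{s'}\le Q^{s/25}E^s.
\end{equation}
The three factors count the surviving entries, the inserted entries, and the short list.

\step{6}{The simple function.}

Define periodic functions on $\OK$ by
$$\xi(v)=|G|\sum_{\mathbf b,\mathbf b'}\mu(v,\mathbf b,\mathbf b')\,[\mathsf T](v,\mathbf b,\mathbf b'),\qquad w(v)=|G|\sum_{\mathbf b,\mathbf b'}\mu(v,\mathbf b,\mathbf b').$$
By \eqref{Fixed}, the real or the imaginary part of $\sum_vW(v/AX)F_1(v)\xi(v)$ is at least $|G|\delta_1/8C$. This is at least $\eta HX^D$, where $\eta>0$ is independent of $Q$ and $H_0$. It remains to show that $\xi$ is $A$-simple.

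Clearly $|\xi|\le w$ and $\EE w\le1$. The function $w$ has period $\mathfrak r$, and $\log\N\mathfrak r\ll Q^2\le H^{1/20}$. Also $w\le Z_+^{-1}(\omega/\vartheta)^{s+s'}$ and $Z_+^{-1}\ll s^D$. So for large $Q$, \eqref{Omega} gives
$$\EE w^2\le s^{3s}\le Q^{s/200}\le H^{1/200}.$$

The quantities $\mu$, $\wt$, $\rho_i^*$ and $\sigma$ are unchanged when $v$ and $y$ are translated by a multiple of $\mathfrak r$. Consequently the pattern of $\xi$ on the tile at $Ay_0$ is determined by two pieces of information. The first is the class of $Ay_0$ modulo $\mathfrak r$. The second is the signs which the leaves take at the vertices $(Ay_0+z,\mathbf b,\mathbf b')$ reached from that tile.

At such a vertex $\|z/A\|\ll s$. Given $\mathbf b$, $\mathbf b'$ and the class of $Ay_0$, the element $z$ lies in one class modulo $b$. All conjugates of $b/A$ are $\gg1$, so there are $O(s^D)$ choices for $z$. By \eqref{Reach}, the total number of signs is
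$$\ll(kr)^s\,Q^{s/25}E^s\,s^D\le Q^{3s/50}\le H^{3/50}.$$
So $\xi$ has at most $\N\mathfrak r\cdot2^{O(H^{3/50})}\le\exp(H^{1/10})$ patterns. This proves Proposition \ref{Structure}.\qed

\section{Orthogonality to simple functions}\label{OrthogonalSection}

This section proves Proposition \ref{Orthogonal} in four steps. Implied constants depend only on $K,\mathcal P,W$. Put
$$S=H^{1/10},\qquad B=H^{1/100}.$$

\step{1}{Extracting a large prime factor.}

Replace $\xi$ by $\xi\cdot\one_{|\xi|\le B}$, which has no more patterns than $\xi$. The difference is at most $w^2/B$, so the sum changes by $O(H^{1-1/200}X^D)$. We may thus assume $|\xi|\le B$.

Let $\mathcal P^*$ be the set of $p\in\mathcal P$ with $H^{1/4}<\log\N p\le H^{1/2}$, and put $\mathcal L=\sum_{p\in\mathcal P^*}1/\N p\asymp\log H$. These primes divide neither $2A$ nor the period of $w$. By the Chinese remainder theorem and a variance computation,
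$$\EE\Big[w(v)\,\Big|1-\frac1{\mathcal L}\sum_{p\in\mathcal P^*}\one_{p\mid v}\Big|\Big]\le\mathcal L^{-1/2}.$$
So we may insert the factor $\mathcal L^{-1}\sum_p\one_{p\mid v}$, with an error $O(HX^D/\sqrt{\log H})$. Write $v=px$. The terms with $p\mid x$ contribute $\ll BHX^D\sum_p\N p^{-2}$, which is negligible.

Split $\mathcal P^*$ into blocks $\mathcal R=\{p\in\mathcal P^*:P<\N p\le2P\}$, with $P$ a power of $2$. Since $\sum_P1/\log P\ll\mathcal L$, it suffices to prove that
\begin{equation}\label{Dyadic}
\Sigma:=\sum_xF(x)\sum_{p\in\mathcal R}\gamma_p\chi_p(x)\,W\Big(\frac{px}{AX}\Big)\xi(px)\ll\frac{HX^D}{B^{1/2}\log P}.
\end{equation}
Put
$$J=P/\log P,\qquad M=H/\log P.$$
Then $|\mathcal R|\ll J$ and $M\ge H^{1/2}$.

\step{2}{Reduction to a maximum over patterns.}

Only $O(HX^D/P)$ values of $x$ occur in $\Sigma$. Apply Cauchy's inequality in $x$ and expand the square as a sum over $p,q\in\mathcal R$. The terms $p=q$ contribute $O(H^2X^{2D}B^2/P)$ to $|\Sigma|^2$, which is acceptable. For $p\ne q$ put $v=pqx$. These terms contribute
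\begin{equation}\label{Off}
\ll\frac{HX^D}P\,\bigg|\sum_{p\ne q}\gamma_{p,q}\sum_{pq\mid v}\chi_p\Big(\frac vp\Big)\overline{\chi_q}\Big(\frac vq\Big)\,\xi_W\Big(\frac vp\Big)\xi_W\Big(\frac vq\Big)\bigg|,
\end{equation}
where $\xi_W(x)=W(x/AX)\xi(x)$ and $\gamma_{p,q}=\gamma_p\overline{\gamma_q}\,\overline{\chi_p}(q)\chi_q(p)$.

Let $T\asymp P^{1/D}$ be a power of $2$. Write $v=ATy+z$ with $y\in\OK$ and $z\in AT\mathcal F\cap\OK$; only $\|y\|\ll X$ occurs. We may replace $W(v/pAX)$ by $W(Ty/pX)$, at a cost which is negligible for large $X$.

Let $Z_p$ be the set of $z$ with $p\mid ATy+z$. It depends only on $y$ modulo $p$. If it is not empty, choose $z_p\in Z_p$ depending only on this class, and write
$$\frac vp=u_p+j_p(z),\qquad u_p=\frac{ATy+z_p}p,\qquad j_p(z)=\frac{z-z_p}p.$$
We have $\|j_p(z)/A\|\ll1$, which has three consequences.
\begin{enumerate}
\item $|Z_p|\ll H$.
\item The differences of the $j_p(z)$ have norm $O(H)<P$. So the $j_p(z)$ are distinct modulo every prime of $\mathcal R$.
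\item The family $\mathcal X_p$ of all functions $z\mapsto\pm\xi(u+j_p(z))$ on $Z_p$, with $u\in\OK$, has at most $e^{O(S)}$ elements. Indeed, such a function is determined by its sign, by $u$ modulo $A$, and by the patterns of $\xi$ on $O(1)$ tiles.
\end{enumerate}

Define
$$\Psi(y)=\max_{(\phi_p)\in\prod\mathcal X_p}\bigg|\sum_{p\ne q}\gamma_{p,q}\sum_{z\in Z_p\cap Z_q}\chi_p\big(u_p+j_p(z)\big)\,\overline{\chi_q}\big(u_q+j_q(z)\big)\,\phi_p(z)\phi_q(z)\bigg|.$$
The part of the sum in \eqref{Off} with a given $y$ is affine in each of the numbers $W(Ty/pX)\in[0,1]$, so it is at most $\Psi(y)$ in absolute value. The function $\Psi$ is periodic modulo $\prod_{p\in\mathcal R}p^2$. Therefore \eqref{Dyadic} will follow from
\begin{equation}\label{Goal}
\EE\Psi\ll JM/B.
\end{equation}

Let $y$ be uniform modulo $\prod p^2$. The classes of $y$ modulo the different $p$ are independent and uniform. Conditionally on them, the classes of $u_p$ modulo $p$ are independent and uniform, because $p\nmid AT$.

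A sum over pairs $p\ne q$ is four times the average, over all partitions $\mathcal R=\mathcal R_1\sqcup\mathcal R_2$, of the sum over $p\in\mathcal R_1$ and $q\in\mathcal R_2$. So it is enough to prove \eqref{Goal} with the sum restricted in this way, for each fixed partition.

\step{3}{Primes with too many intersections.}

Let $\beta(z)$ be the number of $q\in\mathcal R_2$ with $z\in Z_q$. For $p\in\mathcal R_1$ put
$$N_p=\sum_{z\in Z_p}\beta(z)^2.$$
The terms with a given $p$ contribute at most $B^2N_p$.

Fix $Z_p$. The sets $Z_q$ are independent, and each contains a given $z$ with probability $1/\N q$. Since $\sum_q1/\N q\ll1/\log P$, we have $\EE\beta(z)^2\le\EE\beta(z)^4\ll1/\log P$. By (2), each $Z_q$ contains at most one point of $Z_p$. Hence for distinct $z,z'\in Z_p$,
$$\EE\big[\beta(z)^2\beta(z')^2\big]\le\EE\beta(z)^2\cdot\EE\beta(z')^2.$$
With (1) this gives $\EE N_p^2\ll M^2+M\ll M^2$.

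Call $p$ \emph{light} if $N_p\le B^3M$. The primes which are not light contribute to \eqref{Goal} at most
$$\sum_pB^2\,\frac{\EE N_p^2}{B^3M}\ll\frac{JM}B.$$

\step{4}{The light primes.}

Condition on $y$ modulo all primes of $\mathcal R$, and on $u_q$ modulo $q$ for $q\in\mathcal R_2$. This fixes the sets $Z_p$, the families $\mathcal X_p$ and the set of light primes. Fix also a choice $\boldsymbol\phi=(\phi_q)_{q\in\mathcal R_2}$.

For a light $p$ and $\phi_p\in\mathcal X_p$, the terms with this $p$ add up to
$$Y(p,\phi_p)=\sum_{z\in Z_p}c_z\,\chi_p\big(u_p+j_p(z)\big),$$
where the $c_z$ are now constants with $|c_z|\le B^2\beta(z)$. Thus
$$\sum_z|c_z|\le B^5M,\qquad\sum_z|c_z|^2\le B^7M.$$
The character $\chi_p$ is nontrivial because $F$ is genuine. By (2) we may apply Lemma \ref{Weil}, and we take $t=\lceil SB^6\rceil\asymp H^{0.16}$. Markov's inequality gives
$$\PP\big(|Y(p,\phi_p)|>M/B\big)\le\Big(\frac{t^2B^9}M\Big)^t+\frac{2t\,B^{12t}}{\sqrt P}.$$
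Here $t^2B^9/M\ll H^{-0.09}$. The second term is at most $H^{-t}$, since $\log P\gg H^{1/4}$.

Call a light $p$ \emph{bad for $\boldsymbol\phi$} if $|Y(p,\phi_p)|>M/B$ for some $\phi_p\in\mathcal X_p$. By (3), this has probability at most $H^{-t/20}$ for large $H$. These events are independent for different $p$, since each depends only on $u_p$. So the probability that more than $J/B^6$ primes are bad for $\boldsymbol\phi$ is at most
$$2^{|\mathcal R|}\,H^{-tJ/(20B^6)}\le2^{|\mathcal R|}H^{-SJ/20}.$$

There are only $e^{O(SJ)}$ choices of $\boldsymbol\phi$. Hence, outside an event of probability at most $e^{-J}$, no $\boldsymbol\phi$ has more than $J/B^6$ bad primes. In that case the light primes contribute
$$\ll J\cdot\frac MB+\frac J{B^6}\cdot B^5M\ll\frac{JM}B$$
for all choices of patterns at once. The exceptional event contributes $O(e^{-J}JB^5M)$ to the mean. This proves \eqref{Goal}, and with it Proposition \ref{Orthogonal}.\qed

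\section{Proofs of the main theorems}

\begin{lemma}{\bf (General linear forms)}\label{Forms}
Let $L_i(x)=a_ix+b_i$ be non-proportional, and suppose that every prime of $\mathcal P$ is $\equiv1$ modulo $a=a_1\cdots a_k$. Then Theorem \ref{General} holds with $L_i(x)$ in place of $x+h_i$.
\end{lemma}

\begin{proof}
Put $c_i=a/a_i$ and $h_i=c_ib_i$. The $h_i$ are distinct. Define $\tilde F_i(y)=F_i(y/c_i)$ if $y\equiv h_i\pmod a$, and $\tilde F_i(y)=0$ otherwise. These functions are twisted multiplicative with the same characters as the $F_i$. The product $\prod_i\tilde F_i(y+h_i)$ equals $\prod_iF_i(L_i(x))$ if $y=ax$, and vanishes if $a\nmid y$. Apply Theorem \ref{General} to the region $a\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
We may assume $n\nmid2e_1$. Suppose first that $|f_i|=1$ on nonzero ideals. By Lemma \ref{GaussTwist}, the functions $F_i=g^{e_i}f_i$ are twisted multiplicative for a suitable $\mathcal P_{\mathfrak m}$, and $F_1$ is genuine. So Lemma \ref{Forms} applies.

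In general we randomize, as in \cite{Ta}. Replace the values of the $f_i$ at prime powers by independent random variables of absolute value $1$ with the same means. The sum in the theorem is the expectation of the randomized sum, and our estimate is uniform.
\end{proof}

\begin{proposition}{\bf (Independence of the phases)}\label{Invariance}
Let $n'=n/\gcd(n,2)$. Every weak limit, along a sequence $X\to\infty$, of the distribution of
$$\big(g(L_1(x)),\dots,g(L_k(x))\big),\qquad x\in\OK\cap X\Omega,$$
is invariant under multiplication of the coordinates by arbitrary $n'$th roots of unity.
\end{proposition}

\begin{proof}
By Theorem \ref{Main}, the mixed moment $\int\prod_iz_i^{a_i}\overline{z_i}^{\,b_i}$ of the limit vanishes unless $n'\mid a_i-b_i$ for every $i$. A compactly supported measure is determined by its mixed moments.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Kummer}]
By \eqref{Cube}, $g(c)^6=(c/|c|)^2$ for squarefree $c\equiv1\pmod 3$. The proportion of $x$ for which $(L_i(x)/|L_i(x)|)^2$ lies within $\epsilon$ of $1$ is $O(\epsilon)+o(1)$. So in any weak limit, almost surely no coordinate is a sixth root of unity.

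The sixth roots of unity form the boundaries of the three classes on the unit circle. For any other $z$ on the circle, the three numbers $\zeta z$ with $\zeta^3=1$ lie in three different classes. By Proposition \ref{Invariance}, all $3^k$ sequences of classes have the same mass in every weak limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theta}]
Put $\nu=\lambda^{-3}x$. Then $\tau(L_i(\nu))=\tau^*(a_ix+\lambda^3b_i)$, and these forms are non-proportional. By Lemma \ref{ThetaTwist}, the functions $\tau^*/|\tau^*|$ and $T^{-1}\tau^*\one_{|\tau^*|\le T}$, and their complex conjugates, are genuine for any admissible set of primes $\equiv1\pmod9$. So Lemma \ref{Forms} gives the last assertion of the theorem.

Let $k\le3$. By H\"older's inequality and the moment bound in Lemma \ref{ThetaTwist}, the terms in which some factor exceeds $T$ in absolute value contribute $O(T^{-1/2}X^2)$. Let $X\to\infty$ and then $T\to\infty$.
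\end{proof}

\begin{proof}[Proof of Theorem \ref{Sarnak}]
We follow Sarnak's deduction of his conjecture from Chowla's \cite{Sa}. Assume $|f|\le1$ and fix $\epsilon>0$. Since the entropy is zero, there are a cube $\mathcal I\subset\OK$ with $|\mathcal I|\ge\epsilon^{-2}$ and a set $\mathcal V$ of at most $\exp(\epsilon^2|\mathcal I|)$ vectors $(c_j)_{j\in\mathcal I}$, with $|c_j|\le1$, such that every vector $(f(T^jy'))_{j\in\mathcal I}$, $y'\in Y$, is uniformly within $\epsilon$ of one of them.

Average over shifts by $j\in\mathcal I$. The mean of $g(x)f(T^xy)$ over $X\Omega$ then has absolute value at most $\epsilon+o(1)$ plus the mean of
$$\max_{c\in\mathcal V}\ \frac1{|\mathcal I|}\Big|\sum_{j\in\mathcal I}c_j\,g(x+j)\Big|.$$
In any weak limit, Proposition \ref{Invariance} lets us multiply the $g(x+j)$ by independent uniform $n'$th roots of unity. These have mean zero because $n'\ge2$. By Hoeffding's inequality, the expected maximum is $\ll\sqrt{(1+\log|\mathcal V|)/|\mathcal I|}\ll\epsilon$.
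\end{proof}

\begin{remark}
Theorem \ref{General} also applies over $\mathbb Q$. For a nonzero integer $x$ let
$$F(x)=\prod_{2<p<q}\Big(\frac pq\Big)^{v_p(x)v_q(x)},$$
the product being over pairs of primes. By quadratic reciprocity, $F(\pi x)=\big(\frac x\pi\big)F(x)$ for primes $\pi\equiv1\pmod8$ not dividing $x$. Hence each of the $2^k$ sign patterns occurs in $(F(x+1),\dots,F(x+k))$ with natural density $2^{-k}$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AKK} S. Arora, D. Karger and M. Karpinski, \emph{Polynomial time approximation schemes for dense instances of NP-hard problems}, J. Comput. System Sci. 58 (1999), 193--210.

\bibitem{BSZ} J. Bourgain, P. Sarnak and T. Ziegler, \emph{Disjointness of Moebius from horocycle flows}, Dev. Math. 28, Springer, 2013, 67--83.

\bibitem{DE} H. Davenport and P. Erd\H os, \emph{The distribution of quadratic and higher residues}, Publ. Math. Debrecen 2 (1952), 252--265.

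\bibitem{DR} A. Dunn and M. Radziwi\l\l, \emph{Bias in cubic Gauss sums: Patterson's conjecture}, arXiv:2109.07463.

\bibitem{ESS} E. H. El Abdalaoui, I. E. Shparlinski and R. S. Steiner, \emph{Chowla and Sarnak conjectures for Kloosterman sums}, arXiv:2211.00379.

\bibitem{GH} D. Goldfeld and G. Hinkle, \emph{The cubic Pell equation L-function}, arXiv:2209.11874.

\bibitem{HBP} D. R. Heath-Brown and S. J. Patterson, \emph{The distribution of Kummer sums at prime arguments}, J. Reine Angew. Math. 310 (1979), 111--130.

\bibitem{HR} H. A. Helfgott and M. Radziwi\l\l, \emph{Expansion, divisibility and parity}, arXiv:2103.06853.

\bibitem{Ka} I. K\'atai, \emph{A remark on a theorem of H. Daboussi}, Acta Math. Hungar. 47 (1986), 223--225.

\bibitem{LN} R. Lidl and H. Niederreiter, \emph{Finite Fields}, 2nd ed., Cambridge Univ. Press, 1997.

\bibitem{Mc} R. McNamara, \emph{Sarnak's conjecture for sequences of almost quadratic word growth}, arXiv:1901.06460.

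\bibitem{O1} OpenAI, \emph{Ordinary two-point correlations of multiplicative functions}, preprint, 2026, github.com/openai/math.

\bibitem{O2} OpenAI, \emph{An unconditional first moment for cubic Gauss sums}, preprint, 2026, github.com/openai/math.

\bibitem{Pa1} S. J. Patterson, \emph{A cubic analogue of the theta series}, J. Reine Angew. Math. 296 (1977), 125--161.

\bibitem{Pa2} S. J. Patterson, \emph{The distribution of general Gauss sums and similar arithmetic functions at prime arguments}, Proc. London Math. Soc. (3) 54 (1987), 193--215.

\bibitem{Pi} C. Pilatte, \emph{Improved bounds for the two-point logarithmic Chowla conjecture}, arXiv:2310.19357.

\bibitem{Sa} P. Sarnak, \emph{Three lectures on the M\"obius function, randomness and dynamics}, lecture notes, Institute for Advanced Study.

\bibitem{Ta} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016), e8.

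\bibitem{TT} T. Tao and J. Ter\"av\"ainen, \emph{The structure of correlations of multiplicative functions at almost all scales, with applications to the Chowla and Elliott conjectures}, arXiv:1809.02518.

\bibitem{TTV} L. Trevisan, M. Tulsiani and S. Vadhan, \emph{Regularity, boosting, and efficiently simulating every high-entropy distribution}, Proc. 24th IEEE Conference on Computational Complexity, 2009, 126--136.

\bibitem{Va} L. G. Valiant, \emph{Short monotone formulae for the majority function}, J. Algorithms 5 (1984), 363--366.

\end{thebibliography}

\end{document}
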